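\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{kor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\gh}{\widehat{\mathfrak{g}}}
\newcommand{\sh}{\widehat{\mathfrak{s}}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
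\DeclareMathOperator{\End}{End}

\begin{document}

\title[Integrable modules at the critical level]{Integrable modules over the affine Lie superalgebra $\widehat{\mathfrak{sl}}_{M|N}$ at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the characters of all integrable irreducible highest weight modules over $\widehat{\mathfrak{sl}}_{M|N}$, $M>N\geqslant 2$, at the critical level. For $N=1$, the same formula covers all atypical irreducible modules with finite-dimensional top. In particular, we obtain the character of the simple affine vertex superalgebra of $\mathfrak{sl}_{M|N}$ at the critical level for all $M\neq N$. The modules are constructed from a level-rank duality between $\widehat{\mathfrak{sl}}_{M|N}$ and $\widehat{\mathfrak{sl}}_{M-N}$ in which both levels are critical. Each of them is a fiber of a flat family of irreducible modules over a space of monodromy-free opers.
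\end{abstract}

\maketitle

\section{Introduction}

The center of the vacuum module over an affine Lie algebra at the critical level was described by Feigin and Frenkel \cite{FF}. For $\gl_{M|N}$, central elements were constructed by Molev and Ragoucy \cite{MR}, and the center was further studied in \cite{MM,Ad,AFN}. Recently, Bagnoli and Ko\v{z}i\'c \cite{BK} deformed this vacuum module to a quantum vertex superalgebra over the double Yangian, and found families of central elements in it at the critical level.

For Lie algebras, the center determines the irreducible quotients of the vacuum module. By theorems of Frenkel and Gaitsgory \cite{FG1,FG2}, the vacuum module, and more generally every Weyl module, becomes irreducible once the center is specialized. This gives the irreducible characters; see also Arakawa \cite{A1}. For Lie superalgebras, specializing the center is not enough. To our knowledge, even the character of the irreducible quotient of the vacuum module has not been known for general $M$ and $N$.

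This question is a part of the problem, posed by Kac and Wakimoto \cite{KW1,KW2}, of finding the characters of integrable modules over affine Lie superalgebras. Gorelik and Kac \cite{GK} proved the Kac--Wakimoto formula for maximally atypical integrable modules of \emph{noncritical} level. At the critical level, Gorelik \cite{G} found the characters for generic highest weights, which are far from integrable. The case $|M-N|=1$ is contained in the free field construction of level one modules in \cite{KW2}.

In this paper, we solve the problem at the critical level for $\sll_{M|N}$ with $M\neq N$. We may assume that $M>N\geqslant 1$, and we set $n=M-N$. Let $P^+$ be the set of all $\lambda\in\ZZ^n$ with $\lambda_1\geqslant\ldots\geqslant\lambda_n$. To each $\lambda\in P^+$ we attach an irreducible highest weight module $L_\lambda$ of critical level. The module $L_0$ is the irreducible quotient of the vacuum module. Define the series $F_m$ by
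\begin{equation}\label{Fz}
F(z)=\sum_{m\in\ZZ}F_m z^m=\prod_{r=\frac12,\frac32,\ldots}
\frac{\prod_{i=M+1}^{M+N}(1+x_izq^r)(1+x_i^{-1}z^{-1}q^r)}{\prod_{i=1}^{M}(1-x_izq^r)(1-x_i^{-1}z^{-1}q^r)},
\end{equation}
and write $(z;q)_\infty=\prod_{m\geqslant0}(1-zq^m)$. Our main result is the formula
\begin{equation}\label{main}
\ch L_\lambda=\frac{(q;q)_\infty^{\,n}}{\prod_{a<b}(1-q^{\lambda_a-\lambda_b+b-a})}
\sum_{\substack{\nu\in\ZZ^n\\ \nu_1+\ldots+\nu_n=0}}
q^{\sum_b\left(\frac n2\nu_b^2-b\nu_b\right)}\,
\det\big(F_{\lambda_a-a+b-n\nu_b}\big)_{a,b=1}^n ,
\end{equation}
together with the fact that the $L_\lambda$ exhaust the integrable irreducible modules.

In Section \ref{s2}, we collect the known results which we use. In Section \ref{s3}, we consider a Fock space with commuting actions of $\widehat{\sll}_{M|N}$ and $\widehat{\sll}_n$. Both levels are critical, and we show that the two centers have the same image. Commutants in Fock spaces of this kind were studied by Linshaw and Song \cite{LS} by means of arc spaces. The corresponding duality of Gaudin models is due to Huang and Mukhin \cite{HM}, and a different duality at the critical level appears in \cite{CDS}. We do not use these results.

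In Section \ref{s4}, we decompose the Fock space over $\widehat{\sll}_n$. It is not completely reducible, but we prove that it is self-dual and filtered by Weyl modules. The use of such modules at the critical level was suggested by Arakawa's work \cite{A2} on chiral algebras of class $\mathcal S$.

In Section \ref{s5}, we prove that the multiplicity spaces become irreducible once the center is specialized, and we derive \eqref{main}. Finally, in Section \ref{s6}, we show that all integrable modules arise in this way. We do not treat nonintegrable modules for $N\geqslant 2$, nor the deformation of $L_\lambda$ to modules over the double Yangian.

\section{Affine Lie superalgebras at the critical level}\label{s2}

\subsection{The superalgebra $\widehat{\sll}_{M|N}$}
Let $e_{ij}$ be the matrix units of $\gl_{M|N}$. The indices $i\leqslant M$ are even and the remaining ones are odd. Put $\g=\sll_{M|N}$. As $n\neq0$, the superalgebra $\gl_{M|N}$ is the direct sum of $\g$ and the scalars. All $\gh$-modules are of the \emph{critical level} $N-M=-n$, so that the operators $y(r)=y\ot t^r$ satisfy
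$$
[y(r),y'(s)]=[y,y'](r+s)-n\,r\,\delta_{r+s,0}\str(yy').
$$
A module is \emph{positively graded} if it is graded by $\frac12\ZZ$, its components are finite-dimensional and vanish in sufficiently low degrees, and $y(r)$ lowers the degree by $r$. Its lowest component is called the \emph{top}. Isomorphisms are understood up to shifts of degree and parity.

A weight vector is \emph{singular} if it is annihilated by $t\g[t]$ and by all $e_{ij}(0)$ with $i<j$. A positively graded module without proper nonzero graded submodules has no proper nonzero submodules at all. Indeed, an operator which sends the highest component of a vector to the top annihilates its other components.

Let $N\geqslant2$. Following \cite{KW2}, an irreducible highest weight module is \emph{integrable} if its top is finite-dimensional and the real root vectors of $\widehat{\sll}_N$ act locally nilpotently. Note that $\widehat{\sll}_N$ has the positive level $n$, while $\widehat{\sll}_M$ has the negative level $-n$.

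For a weight $\mu=\sum_i\mu_i\ep_i$ of $\gl_{M|N}$, set
\begin{equation}\label{xieta}
\xi_i=\mu_i-i+1\quad(i=1,\ldots,M),\qquad \eta_j=-\mu_{M+j}-M+j\quad(j=1,\ldots,N).
\end{equation}
The weight is \emph{atypical} if $\xi_i=\eta_j$ for some $i,j$. Two highest weights have the same central character if and only if they have the same rational function
\begin{equation}\label{chi}
\chi_\mu(u)=\prod_i(u-\xi_i)\Big/\prod_j(u-\eta_j).
\end{equation}
Moreover, the center of $\U(\gl_{M|N})$ is generated by any central elements with the symbols $\str y^k$, $k\geqslant1$; see \cite[Chap. 2]{CW}.

Let $V(\g)$ be the vacuum module. The classical limit of the quantum vertex superalgebra of \cite{BK} at the critical level is the tensor product of $V(\g)$ with a commutative vertex algebra which comes from the scalars. The \emph{center} of $V(\g)$ is its subspace of $\g[t]$-invariants. By \cite{MR}, for every $k\geqslant2$ it contains a vector $s_k$ of degree $k$ with the symbol $\str y^k$. We index the modes so that $s_k(r)$ lowers the degree by $r$. The mode $s_k(0)$ acts on vectors annihilated by $t\g[t]$ as a central element of $\U(\g)$ with the same symbol. Hence the eigenvalues of all $s_k(0)$ on a singular vector of weight $\mu$, together with $\sum_i\mu_i$, determine $\chi_\mu$.

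\subsection{The algebra $\widehat{\sll}_n$}
Put $\s=\sll_n$, $\s_+=t\s[t]$ and $\s_-=t^{-1}\s[t^{-1}]$. All $\sh$-modules are of the critical level $-n$. For $\lambda\in P^+$, let $V_\lambda$ be the irreducible $\gl_n$-module of highest weight $\lambda$, and let $\VV_\lambda$ be the Weyl module over $\sh$ induced from it. The center of the vacuum module $V(\s)$ contains vectors $S_2,\ldots,S_n$ with the symbols $\tr y^2,\ldots,\tr y^n$. For any choice of such vectors, define the graded polynomial algebras
$$
Z=\CC[S_k(-m):m\geqslant1]\quad\supset\quad Z_0=\CC[S_k(-m):m\geqslant k].
$$
They act on smooth $\sh$-modules by endomorphisms. We write $A^+$ for the augmentation ideal of a graded algebra $A$.

\begin{thm}[\cite{FF,EF,FG1,FG2}]\label{known}
Let $\lambda\in P^+$ and $Z_\lambda=\End_{\sh}\VV_\lambda$.
\begin{enumerate}
\item The center of $V(\s)$ equals $Z_0\vac\cong Z_0$, and $\VV_\lambda$ is free over $Z_0$.
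\item The map $Z\to Z_\lambda$ is surjective. The algebra $Z_\lambda$ is the algebra of functions on an infinite-dimensional affine space of monodromy-free opers. It is a graded polynomial algebra with the Hilbert series
\begin{equation}\label{hilb}
(q;q)_\infty^{1-n}\prod_{a<b}\big(1-q^{\lambda_a-\lambda_b+b-a}\big).
\end{equation}
\item The module $\VV_\lambda$ is free over $Z_\lambda$, and $\LL_\lambda=\VV_\lambda/Z_\lambda^+\VV_\lambda$ is irreducible.
\end{enumerate}
\end{thm}

We shall often use the following fact. A graded module bounded from below is free over a positively graded polynomial algebra if and only if the generators form a regular sequence on it. Their order is irrelevant.

\section{The Fock space}\label{s3}

\subsection{Two commuting actions}
Consider the superalgebra generated by $\beta^a_{i,r}$ and $\gamma^a_{i,r}$, where $a=1,\ldots,n$, $i=1,\ldots,M+N$ and $r\in\ZZ+\frac12$. These elements have the parity of $i$, and their only nonzero supercommutators are given by
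$$
[\gamma^a_{i,r},\beta^a_{i,-r}]=1 .
$$
Let $\FF$ be the irreducible module generated by a vector $\vac$ which is annihilated by all generators with $r>0$. It is a vertex superalgebra, and it is positively graded so that the generators with the index $r$ lower the degree by $r$. Define
$$
e_{ij}(m)=\sum_{a,r}:\!\beta^a_{i,r}\gamma^a_{j,m-r}\!:\,,\qquad
E_{ab}(m)=\sum_{i,r}:\!\beta^a_{i,r}\gamma^b_{i,m-r}\!:\,,\qquad J(m)=\sum_aE_{aa}(m).
$$
By Wick's theorem, the operators $e_{ij}(m)$ define an action of $\gh$ of level $-n$. The operators $E_{ab}(m)$ define an action of $\widehat{\gl}_n$ of level $-M+N=-n$, and the two actions commute. Thus both $\gh$ and $\sh$ act at the critical level.

The operators $J(m)$ span a Heisenberg algebra of nonzero level. Therefore,
\begin{equation}\label{omega}
\FF=\CC[J(-1),J(-2),\ldots]\ot\Omega,\qquad \Omega=\{v\in\FF: J(m)v=0\text{ for all }m>0\}.
\end{equation}
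We identify $\Omega$ with $\FF/\sum_{m>0}J(-m)\FF$. The operator $J(0)=\sum_ie_{ii}(0)$ is called the \emph{charge}.

The anti-involution $\beta^a_{i,r}\leftrightarrow\gamma^a_{i,-r}$ defines a nondegenerate symmetric bilinear form on $\FF$ with $\langle\vac,\vac\rangle=1$. The adjoints of $e_{ij}(m)$ and $E_{ab}(m)$ are $e_{ji}(-m)$ and $E_{ba}(-m)$. The restriction of the form to $\Omega$ is nondegenerate.

Let $k=M+N$. The vector $\beta^1_{k,-1/2}\cdots\beta^n_{k,-1/2}\vac$ is a vacuum vector for the generators shifted by
$$
\beta^a_{k,r}\mapsto\beta^a_{k,r-1},\qquad\gamma^a_{k,r}\mapsto\gamma^a_{k,r+1}.
$$
Hence this shift is implemented by a linear bijection $\Sigma\colon\FF\to\FF$. The map $\Sigma$ commutes with $\sh$ and with $J(m)$ for $m\neq0$, and it raises the charge by $n$. On $\gh$, it induces the \emph{spectral flow} automorphism $\sigma$. This automorphism sends $e_{kj}(m)$ to $e_{kj}(m-1)$ and $e_{jk}(m)$ to $e_{jk}(m+1)$ for $j\neq k$.

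For $\lambda\in P^+$, choose $p$ such that $\lambda_1,\ldots,\lambda_p\geqslant0\geqslant\lambda_{p+1},\ldots,\lambda_n$. Introduce the minors
$$
\Delta_a=\det\big(\beta^b_{i,-1/2}\big)_{1\leqslant i,b\leqslant a},\qquad
\Delta'_a=\det\big(\gamma^b_{i+N,-1/2}\big)_{a\leqslant i,b\leqslant n}.
$$
Let $v_\lambda\in\Omega$ be the product of powers of $\Delta_1,\ldots,\Delta_p,\Delta'_{p+1},\ldots,\Delta'_n$ whose $\gl_n$-weight is $\lambda$. Its $\gl_{M|N}$-weight is
\begin{equation}\label{hw}
\Lambda_\lambda=\sum_{a\leqslant p}\lambda_a\ep_a+\sum_{a>p}\lambda_a\ep_{a+N}.
\end{equation}
The generators $\beta$ and $\gamma$ in $v_\lambda$ have no upper index and no lower index in common. So $v_\lambda$ is annihilated by all $e_{ij}(m)$ and $E_{ab}(m)$ with $m>0$. It is a highest weight vector for $\gl_n$. It is also one for $\gl_{M|N}$ if the odd indices are placed between $p$ and $p+1$. Moreover, $\langle v_\lambda,v_\lambda\rangle\neq0$, because the form is definite on real polynomials of a fixed bidegree in the even generators $\beta$ and $\gamma$.

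If $\lambda$ is a \emph{partition}, i.e., if $\lambda_n\geqslant0$, we take $p=n$. Then $v_\lambda$ is singular.

\subsection{The associated graded space}
Filter $\FF$ by the number of generators applied to $\vac$. Then $\Pc=\gr\FF$ is the free supercommutative algebra on the coefficients of the series
$$
\beta^a_i(t)=\sum_{s\geqslant0}\beta^a_{i,-s-1/2}\,t^s,\qquad \gamma^a_i(t)=\sum_{s\geqslant0}\gamma^a_{i,-s-1/2}\,t^s.
$$
Let $X(t)$ be the $n\times n$ matrix with the entries $\sum_i\beta^a_i(t)\gamma^b_i(t)$. The symbols of $E_{ab}(-1),E_{ab}(-2),\ldots$ are the coefficients of $X_{ab}(t)$. The operators $e_{ij}(m)$ with $m\geqslant0$ preserve the filtration. On $\Pc$, they act by the derivations
$$
\beta^a_j(t)\mapsto t^m\beta^a_i(t),\qquad\gamma^a_i(t)\mapsto\pm t^m\gamma^a_j(t),
$$
which annihilate $X(t)$. We write $\Delta=\Delta_n\in\Pc$.

The proof of the next lemma is an antidiagonal degeneration of the kind used by Knutson \cite{Kn}.

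\begin{lem}\label{regular}
The coefficients of $\tr X(t),\ldots,\tr X(t)^n$, together with $\Delta$, form a regular sequence in $\Pc$.
\end{lem}

\begin{proof}
We may replace $\tr X^k$ by the sum $P_k$ of the principal $k\times k$ minors of $X$. The index $n+1$ is even because $N\geqslant1$. In this proof only, we rename it to $0$. Give all coefficients of $\beta^a_i(t)$ and $\gamma^a_i(t)$ the weight $(a+i)^2$ if $0\leqslant i\leqslant n$, and a very large weight otherwise. It suffices to show that the parts of lowest weight form a regular sequence.

Consider the sum $\sum_{s=1}^k(a_s+i_s)^2$ with distinct $a_s\geqslant1$ and distinct $i_s\geqslant0$. It is minimal exactly when the $a_s$ are $1,\ldots,k$ and $a_s+i_s=k$ for all $s$. By the Cauchy--Binet formula, the lowest parts of $P_k(t)$ and $\Delta$ are therefore, up to sign,
$$
\prod_{a=1}^k\beta^a_{k-a}(t)\,\gamma^a_{k-a}(t)\qquad\text{and}\qquad\prod_{a=1}^n\beta^a_{n+1-a}(0).
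$$
These $n+1$ products involve disjoint sets of even variables. The first $m$ coefficients of a product of distinct series cut out a union of linear subspaces of codimension $m$, so they form a regular sequence.
\end{proof}

Set $\overline\Omega=\Omega/Z_0^+\Omega$. The symbols of the operators $J(-m)$, $m>0$, and of the generators of $Z_0$ are related to the coefficients of $\tr X(t),\ldots,\tr X(t)^n$ by an invertible triangular substitution. Hence Lemma \ref{regular} has the following consequence.

\begin{kor}\label{free0}
The module $\Omega$ is free over $Z_0$. For the induced filtrations, $\gr\Omega$ is the quotient of $\Pc$ by the coefficients of $\tr X(t)$, and $\gr\overline\Omega$ is the quotient of $\Pc$ by the coefficients of $\tr X(t),\ldots,\tr X(t)^n$. The element $\Delta$ is not a zero divisor in either quotient.
\end{kor}

\begin{lem}\label{slice}
Let $w$ be a nonzero singular vector for $\gh$ in $\Omega$ or in $\overline\Omega$, of $\gl_{M|N}$-weight $\mu$.
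\begin{enumerate}
\item We have $\mu_j\leqslant0$ for all $j>n$.
\item If $\mu=\Lambda_\lambda$ for a partition $\lambda$, then $w\in\U(\sh)v_\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
The symbol $\bar w$ of $w$ is also singular. By Corollary \ref{free0}, we may study it after inverting $\Delta$. The matrix $B(t)=(\beta^a_i(t))_{i,a\leqslant n}$ then becomes invertible. Define the series $u_{ji}(t)$, $i\leqslant n<j$, by
$$
\beta^a_j(t)=\sum_{i\leqslant n}u_{ji}(t)\,\beta^a_i(t).
$$
The series $\gamma^b_i(t)$ with $i\leqslant n$ can be expressed through $X(t)$ and the other series. Thus $\Pc[\Delta^{-1}]$ is freely generated by the coefficients of
$$
B(t),\qquad u_{ji}(t),\qquad X(t),\qquad \gamma^a_j(t)\quad(j>n),
$$
with $\Delta$ inverted. The ideals in Corollary \ref{free0} involve only $X(t)$.

In these coordinates, $e_{ij}(m)$ with $i\leqslant n<j$ and $m\geqslant0$ is the partial derivative with respect to the coefficient of $t^m$ in $u_{ji}(t)$. So $\bar w$ does not involve the $u_{ji}(t)$. For $j>n$, the operator $e_{jj}(0)$ annihilates $B(t)$ and $X(t)$, and it acts on $\gamma^a_j(t)$ by $-1$. This proves (1).

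In case (2), it also follows that $\bar w$ involves only $B(t)$ and $X(t)$. Let $k$ be an odd index. The elements $e_{ii'}(m)+\delta_{ii'}e_{kk}(m)$ with $i,i'\leqslant n$ and $m>0$ belong to $t\g[t]$. On functions of $B(t)$ and $X(t)$, they act as $t\gl_n[t]$ by translations of $B(t)$. Hence $\bar w$ depends only on $B(0)$ and $X(t)$.

As a function of $B(0)\in GL_n$, the symbol $\bar w$ is a highest weight vector of weight $\lambda$ for the action on the lower indices. By the Peter--Weyl theorem, such functions form the space $\U(\s)v_\lambda$. Therefore, $\bar w$ is the symbol of some $w'\in\U(\s_-)\U(\s)v_\lambda$. The vector $w'$ is singular of weight $\mu$, since $\sh$ commutes with $\gh$. The difference $w-w'$ lies in a lower term of the filtration, and (2) follows by induction.
\end{proof}

The proof shows that the coefficients of $X(t)$ are algebraically independent. So $V(\s)$ embeds in $\Omega$, and its PBW filtration is induced from $\FF$, with the degrees doubled.

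\begin{pro}\label{centers}
The homomorphism $V(\g)\to\FF$ maps the center of $V(\g)$ onto the center of $V(\s)$. The images of $s_2,\ldots,s_n$ can be taken as $S_2,\ldots,S_n$.
\end{pro}

\begin{proof}
The image of a central vector lies in $\Omega$ and is singular of weight $0$. By Lemma \ref{slice}, it belongs to $V(\s)$. It is annihilated by $\s[t]$, as is the whole image of $V(\g)$. So it is central in $V(\s)$.

The matrix $X=X(0)$ is a product of an $n\times(M|N)$ matrix and an $(M|N)\times n$ matrix. Their product $Y$ in the opposite order is the matrix of symbols of the $e_{ij}(-1)$. We have $\str Y^j=\tr X^j$ for all $j\geqslant0$, where for $j=0$ both sides are equal to $n$. Hence the image of $s_k$ has the symbol
$$
\str\big(Y-n^{-1}\str Y\big)^k=\tr\big(X-n^{-1}\tr X\big)^k .
$$
Now apply Theorem \ref{known}(1).
\end{proof}

\section{The Fock space as a module over $\widehat{\sll}_n$}\label{s4}

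The operators $J(0),S_2(0),\ldots,S_n(0)$ preserve the graded components of $\Omega$ and commute with $\gh$ and $\sh$. On the top of a highest weight $\sh$-module, they act as generators of the center of $\U(\gl_n)$. So their generalized eigenspaces give a decomposition
$$
\Omega=\bigoplus_{\lambda\in P^+}\Omega_\lambda
$$
in which every highest weight subquotient of $\Omega_\lambda$ has the top $V_\lambda$. Contragredient duality preserves irreducible highest weight modules, so the summands are mutually orthogonal.

Define the $\gh$-modules
$$
W_\lambda=\Hom_{\sh}(\VV_\lambda,\Omega_\lambda),\qquad L_\lambda=W_\lambda/Z_\lambda^+W_\lambda .
$$
We regard $W_\lambda$ as the space of $\gl_n$-highest weight vectors in $\Omega_\lambda^{\s_+}=V_\lambda\ot W_\lambda$. In particular, $v_\lambda\in W_\lambda$. The modes of central vectors of $V(\s)$ act on $W_\lambda$ through $Z_\lambda$.

Fix $\lambda$, and choose $m_0\geqslant\lambda_1-\lambda_n+n$. By \eqref{hilb}, the algebra $Z_\lambda$ has exactly $n-1$ free generators in each degree $m>m_0$. Since $Z\to Z_\lambda$ is surjective, we can take these to be the images of the elements of the set
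$$
T=\{S_k(-m):m>m_0,\ k=2,\ldots,n\}.
$$
Lift the remaining generators to homogeneous elements $u_1,\ldots,u_l\in Z$. Then $A=\CC[u_1,\ldots,u_l,T]$ maps isomorphically onto $Z_\lambda$. Similarly, $Z_0=\CC[\zeta_1,\ldots,\zeta_l,T]$. In both cases, $l=(n-1)m_0-\binom n2$.

\begin{lem}\label{freeA}
The module $\Omega_\lambda$ is free over $A$.
\end{lem}

\begin{proof}
By Corollary \ref{free0}, $\Omega_\lambda$ is free over $Z_0$. So it is free over $\CC[T]$, and $\zeta_1,\ldots,\zeta_l$ is a regular sequence on $K=\Omega_\lambda/T\Omega_\lambda$. We have to show the same for $u_1,\ldots,u_l$.

The space $K$ is a module over the Noetherian polynomial ring $R=Z/(T)$. Let $I$ be the kernel of the map $R\to Z_\lambda/(T)\cong\CC[u_1,\ldots,u_l]$. The submodule of $\Omega_\lambda$ generated by finitely many graded components has a finite filtration by quotients of $\VV_\lambda$. Hence each element of $K$ is annihilated by a power of $I$.

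By Theorem \ref{known}, $\VV_\lambda$ is free over both $Z_0$ and $Z_\lambda$. It follows that $\zeta_1,\ldots,\zeta_l$ is a regular sequence in $R/I$. Thus the ideals $(\zeta)+I$ and $(u)+I$ both have the radical $R^+$, and the local cohomology groups satisfy
$$
H^i_{(u)}(K)=H^i_{R^+}(K)=H^i_{(\zeta)}(K)\qquad\text{for all }i.
$$
For any module over a Noetherian ring, the higher Koszul homology of a sequence of $l$ elements vanishes if and only if the corresponding local cohomology vanishes in degrees $i<l$; see \cite{FI}. Hence the higher Koszul homology of $u_1,\ldots,u_l$ on $K$ vanishes, as required.
\end{proof}

\begin{lem}\label{flag}
The module $\Omega_\lambda$ has an increasing exhaustive filtration by $\sh$-submodules with the successive quotients $\VV_\lambda\ot U_d$. Here $U_d$ is finite-dimensional and the top of $\VV_\lambda\ot U_d$ is in degree $d$. Moreover, $H^i(\s_+,\Omega_\lambda)=0$ for $i>0$.
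\end{lem}

\begin{proof}
The top of $\Omega_\lambda$ has the form $V_\lambda\ot U_d$, so we obtain a map $\VV_\lambda\ot U_d\to\Omega_\lambda$ of free $A$-modules. Modulo $A^+$, it becomes the map
$$
\LL_\lambda\ot U_d\to\Omega_\lambda/A^+\Omega_\lambda.
$$
This map is injective on the top, and hence injective because $\LL_\lambda$ is irreducible. Therefore, the original map is injective and its cokernel is free over $A$. We repeat the argument for the cokernel, whose top has a higher degree.

In particular, $\Omega_\lambda$ is free over $\U(\s_-)$. The bilinear form identifies the graded cohomology $H^i(\s_+,\Omega_\lambda)$ with the graded dual of $H_i(\s_-,\Omega_\lambda)$, which vanishes for $i>0$.
\end{proof}

\begin{pro}\label{mult}
For every $\lambda\in P^+$, the following holds.
\begin{enumerate}
\item The module $W_\lambda$ is free over $Z_\lambda$, and $W_\lambda/Z_0^+W_\lambda$ embeds in $\overline\Omega$.
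\item The radical of the bilinear form on $W_\lambda$ is $Z_\lambda^+W_\lambda$.
\item The character of $L_\lambda$, i.e., the trace of $q^{\deg}\prod_ix_i^{e_{ii}(0)}$, is given by \eqref{main}.
\end{enumerate}
\end{pro}

\begin{proof}
(1) Let $f$ be one of the generators of $A$ or $Z_0$. Consider the exact sequence
$$
0\to\Omega_\lambda\xrightarrow{\ f\ }\Omega_\lambda\to\Omega_\lambda/f\Omega_\lambda\to0 .
$$
By Lemma \ref{flag} and the long exact sequence, the quotient has no higher $\s_+$-cohomology. Furthermore, $f$ is injective on $W_\lambda$, and $\Hom_{\sh}(\VV_\lambda,\Omega_\lambda/f\Omega_\lambda)=W_\lambda/fW_\lambda$.

We continue with the other generators of the same algebra. Only finitely many of them matter in each degree. It follows that $W_\lambda$ is free over $A\cong Z_\lambda$, and that
\begin{equation}\label{homs}
\Hom_{\sh}(\VV_\lambda,\Omega_\lambda/A^+\Omega_\lambda)=L_\lambda,\qquad
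\Hom_{\sh}(\VV_\lambda,\Omega_\lambda/Z_0^+\Omega_\lambda)=W_\lambda/Z_0^+W_\lambda .
\end{equation}

(2) By Lemma \ref{flag}, $\Omega_\lambda/\s_-\Omega_\lambda=V_\lambda\ot U$ with $U=\bigoplus_dU_d$. The orthogonal complement of $\Omega_\lambda^{\s_+}$ is $\s_-\Omega_\lambda$. So $U$ is the graded dual of $W_\lambda$, and the radical is the kernel of the natural map $W_\lambda\to U$.

The adjoint of an element of $A^+$ lowers the degree and preserves all $\sh$-submodules. Hence it annihilates $\Omega_\lambda^{\s_+}$, and so $A^+\Omega_\lambda\subset\s_-\Omega_\lambda$. Thus $W_\lambda\to U$ factors through $L_\lambda$. Also, the module $\Omega'=\Omega_\lambda/A^+\Omega_\lambda$ has the same $\s_-$-coinvariants as $\Omega_\lambda$.

The module $\Omega'$ is filtered by the modules $\LL_\lambda\ot U_d$. By \eqref{homs}, it contains $\LL_\lambda\ot L_\lambda$. In the quotient $\Omega''=\Omega'/(\LL_\lambda\ot L_\lambda)$, the composition factor $\LL_\lambda$ with the top in degree $d$ occurs exactly $\dim U_d-\dim(L_\lambda)_d$ times. As taking coinvariants is right exact, this number bounds from above the multiplicity of $V_\lambda$ in $(\Omega''/\s_-\Omega'')_d$. On the other hand, that multiplicity is the dimension of the cokernel of $(L_\lambda)_d\to U_d$. Hence this map is injective.

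(3) Let $z_1,\ldots,z_n$ keep track of the $\gl_n$-weights. By \eqref{omega}, Lemma \ref{flag} and the equality $\ch U=\ch W_\lambda$, we have
$$
\ch\FF=\prod_{a=1}^nF(z_a)=\sum_{\lambda\in P^+}\frac{\ch V_\lambda\cdot\ch W_\lambda}{\prod_{a,b}(qz_a/z_b;q)_\infty}.
$$
By the Weyl character formula, $\ch W_\lambda$ is the coefficient of $z^\lambda$ in
$$
\prod_{a<b}(1-z_b/z_a)\prod_{a,b}(qz_a/z_b;q)_\infty\prod_aF(z_a).
$$
By the Macdonald identity \cite{Mac} of type $A_{n-1}^{(1)}$, the first two products together are equal to
$$
(q;q)_\infty\sum_{\nu_1+\ldots+\nu_n=0}q^{\sum_b\left(\frac n2\nu_b^2-b\nu_b\right)}\det\big(z_a^{\,a-b+n\nu_b}\big)_{a,b=1}^n .
$$
It remains to extract the coefficient of $z^\lambda$ and, by (1), to divide by \eqref{hilb}.
\end{proof}

\section{Irreducible modules and their characters}\label{s5}

By Proposition \ref{mult}, the form on $L_\lambda$ is nondegenerate and the image of $v_\lambda$ in $L_\lambda$ is nonzero. We denote this image by the same symbol.

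\begin{lem}\label{unique}
If $\lambda$ is a partition, every homogeneous singular vector of $L_\lambda$ is a multiple of $v_\lambda$.
\end{lem}

\begin{proof}
Let $w\neq0$ be such a vector and $\mu$ its $\gl_{M|N}$-weight. The algebra $Z_\lambda/Z_0^+Z_\lambda$ is finite-dimensional, as shown in the proof of Lemma \ref{freeA}. Let $f$ be a nonzero homogeneous element of it of the highest possible degree $e$. By Proposition \ref{mult}(1), multiplication by $f$ gives an embedding of $\gh$-modules
$$
L_\lambda\hookrightarrow W_\lambda/Z_0^+W_\lambda\subset\overline\Omega .
$$
Applying Lemma \ref{slice}(1) to $fw$, we find $\mu_j\leqslant0$ for $j>n$.

By Proposition \ref{centers}, each $s_k(0)$ acts on $W_\lambda$ as an element of degree zero of $Z_\lambda$, i.e., as a scalar. The charge is also constant on $W_\lambda$. Hence $w$ and $v_\lambda$ have the same central character, so that
$$
\chi_\mu(u)=\chi_{\Lambda_\lambda}(u)=\prod_{a=1}^n(u-\lambda_a+a-1).
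$$
The $n$ distinct zeros on the right are all at least $1-n$. By \eqref{chi}, they occur among the numbers $\xi_i=\mu_i-i+1$. But $\xi_i\leqslant-n$ for $i>n$, and $\xi_1>\ldots>\xi_n$ because the graded components are finite-dimensional. Therefore, $\mu_a=\lambda_a$ for $a\leqslant n$. Comparing the charges gives $\sum_{j>n}\mu_j=0$, and so $\mu=\Lambda_\lambda$.

By Lemma \ref{slice}(2), $fw$ lies in $\U(\sh)v_\lambda\subset\overline\Omega$, which is a quotient of $\VV_\lambda/Z_0^+\VV_\lambda$. By Theorem \ref{known}(3), the composition factors of this module have their tops in degrees at most $\deg v_\lambda+e$. Since $fw$ is a highest weight vector for $\sh$, we conclude that $\deg w\leqslant\deg v_\lambda$.

Finally, a vector of charge $\sum_a\lambda_a$ and of degree at most $\deg v_\lambda=\frac12\sum_a\lambda_a$ is a polynomial in the $\beta^a_{i,-1/2}$. For $w$, only the indices $i\leqslant n$ occur, since its weight is $\Lambda_\lambda$. By the $(GL_n,GL_n)$-duality, $w$ is a multiple of $v_\lambda$.
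\end{proof}

\begin{thm}\label{mainthm}
For every $\lambda\in P^+$, the $\gh$-module $L_\lambda$ is irreducible and its character is given by \eqref{main}. Its top is the irreducible $\g$-module of highest weight \eqref{hw}, where the odd indices are placed between $p$ and $p+1$. In particular, $L_0$ is the irreducible graded quotient of the vacuum module $V(\g)$.
\end{thm}

\begin{proof}
Suppose first that $\lambda$ is a partition. Every nonzero graded submodule of $L_\lambda$ has a singular vector in its top, so it contains $v_\lambda$ by Lemma \ref{unique}. The orthogonal complement of $\U(\gh)v_\lambda$ is a graded submodule. It does not contain $v_\lambda$, so it is zero. As the form is nondegenerate, $\U(\gh)v_\lambda=L_\lambda$. Thus $L_\lambda$ is irreducible.

The map $\Sigma$ commutes with $\sh$ and raises the charge by $n$. So it induces bijections
\begin{equation}\label{flow}
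L_\lambda\to L_{\lambda+(1,\ldots,1)},\qquad\lambda\in P^+,
\end{equation}
which intertwine the actions of $\gh$ up to the automorphism $\sigma$. Since $\lambda+(c,\ldots,c)$ is a partition for large $c$, all $L_\lambda$ are irreducible.

The vector $v_\lambda$ is annihilated by $t\g[t]$, so it lies in the top, and it is a highest weight vector there. The character was found in Proposition \ref{mult}.
\end{proof}

For example, take $\g=\sll_{3|1}$ and set $x_i=1$. Formula \eqref{main} gives
$$
\ch L_0=1+15q+128q^2+\ldots,
$$
while $\ch V(\g)=1+15q+129q^2+\ldots$. The difference in degree $2$ is the Sugawara vector.

We conclude this section with the supersymmetric form of Theorem \ref{known}(3).

\begin{kor}
The $\gh$-module $W_\lambda$ is generated by $v_\lambda$ and is free over $Z_\lambda$. For every homomorphism $\psi\colon Z_\lambda\to\CC$, the quotient $W_\lambda/(\ker\psi)W_\lambda$ is irreducible. In particular, $W_0$ is a quotient of $V(\g)$ whose center is the Feigin--Frenkel center of $\widehat{\sll}_{M-N}$.
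\end{kor}

\begin{proof}
By Proposition \ref{centers}, the algebra $Z_\lambda$ acts through the modes of the $s_k$. So it preserves $\U(\gh)v_\lambda$, and the first assertion follows from Theorem \ref{mainthm} and the graded Nakayama lemma.

Filter $W_\lambda/(\ker\psi)W_\lambda$ by degree. Since $W_\lambda$ is free over $Z_\lambda$, the associated graded module is $L_\lambda$. The associated graded of a nonzero submodule is therefore all of $L_\lambda$, so the submodule is the whole module.

Finally, the center of $W_0$ lies in $V(\s)$ by Lemma \ref{slice}. It is annihilated by $\s[t]$, so it lies in the center of $V(\s)$. The reverse inclusion follows from Proposition \ref{centers}.
\end{proof}

\section{Integrable modules}\label{s6}

In this section, we show that Theorem \ref{mainthm} covers all integrable modules. We use odd reflections, as in the integrability criterion of Kac and Wakimoto \cite{KW2}.

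\begin{thm}\label{class}
Let $L$ be an irreducible highest weight $\gh$-module of critical level with finite-dimensional top.
\begin{enumerate}
\item If $N\geqslant2$, then $L$ is integrable if and only if $L\cong L_\lambda$ for some $\lambda\in P^+$.
\item If $N=1$, then the top of $L$ is atypical if and only if $L\cong L_\lambda$ for some $\lambda\in P^+$.
\end{enumerate}
\end{thm}

\begin{proof}
The algebra $\widehat{\sll}_N$ acts only on the fermionic factor of $\FF$, which is integrable. The weight \eqref{hw} is orthogonal to the isotropic simple root $\ep_{M+N}-\ep_{p+1}$, so it is atypical. Hence the modules $L_\lambda$ have the stated properties.

Conversely, let $\Lambda$ be the highest weight of $L$ for the standard simple roots $\ep_i-\ep_{i+1}$ and $\delta+\ep_{M+N}-\ep_1$. Extend its finite part to $\gl_{M|N}$, and define $\xi_i$ and $\eta_j$ by \eqref{xieta}. These numbers are determined up to a common additive constant. As the top is finite-dimensional, the $\xi_i$ strictly decrease and the $\eta_j$ strictly increase, in both cases by integers. Since the level is critical, $(\Lambda+\rho,\delta)=0$. So, for all $r\in\ZZ$,
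$$
(\Lambda+\rho,\ep_i-\ep_{M+j}+r\delta)=\xi_i-\eta_j,\qquad
(\Lambda+\rho,\ep_{M+j}-\ep_{M+j'}+r\delta)=\eta_j-\eta_{j'}.
$$

The odd reflection in an isotropic simple root $\alpha$ adds $\alpha$ to $\Lambda+\rho$ if $(\Lambda+\rho,\alpha)=0$, and leaves $\Lambda+\rho$ unchanged otherwise. Apply consecutively the reflections in $\delta+\ep_{M+N}-\ep_i$ for $i=1,\ldots,M$. The $i$-th one lowers both $\xi_i$ and the current value of $\eta_N$ by $1$ if they are equal, and does nothing otherwise.

Let $\eta'$ be the first of the numbers $\eta_N,\eta_N-1,\ldots$ which is not among the $\xi_i$. The total effect of the reflections is to replace $\eta_N$ by $\eta'$. If $\eta'\neq\eta_N$, the element $\eta_N$ of the set $\{\xi_1,\ldots,\xi_M\}$ is also replaced by $\eta'$. The new simple roots are the standard ones for the ordered sequence
\begin{equation}\label{neworder}
\ep_1,\ldots,\ep_M,\ \ep_{M+N}+\delta,\ \ep_{M+1},\ldots,\ep_{M+N-1}.
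\end{equation}

If $N\geqslant2$, one of these is the even root $\delta+\ep_{M+N}-\ep_{M+1}$. Integrability with respect to it gives $\eta_1-\eta'\in\ZZ_{>0}$. Therefore,
\begin{equation}\label{interval}
\{\eta_1,\eta_1+1,\ldots,\eta_N\}\subset\{\xi_1,\ldots,\xi_M\}.
\end{equation}
If $N=1$, then \eqref{interval} is the assumption of atypicality. In both cases, the set $C=\{\xi_i\}\setminus\{\eta_j\}$ has $n$ elements.

The simple system for \eqref{neworder} is the image of the standard one under an automorphism of $\gh$, composed of $\sigma^{\pm1}$ and a permutation of the odd indices. Twist $L$ by this automorphism. We obtain an irreducible highest weight module whose numbers $\eta$ are $\eta',\eta_1,\ldots,\eta_{N-1}$. It has the same set $C$, and it again satisfies \eqref{interval}.

Each such twist lowers the largest of the numbers $\eta_j$. After finitely many steps, all $\eta_j$ are smaller than all elements of $C$. By \eqref{interval}, they are then consecutive. Choose the additive constant so that $\eta_N=-n$. Then $C=\{\lambda_a-a+1:a=1,\ldots,n\}$ for a partition $\lambda$, and the highest weight is $\Lambda_\lambda$. So a twist of $L$ is isomorphic to $L_\lambda$.

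By \eqref{flow}, the family of the modules $L_\lambda$ is closed under twisting by $\sigma^{\pm1}$. It is also closed under permutations of the odd indices, which act on $\FF$ and commute with $\widehat{\gl}_n$. Hence $L$ belongs to this family.
\end{proof}

\begin{kor}
Let $M>N\geqslant2$. Up to a shift of the grading, the character of every integrable irreducible highest weight $\widehat{\sll}_{M|N}$-module of critical level is given by \eqref{main} for some $\lambda\in P^+$.
\end{kor}

\end{document}
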